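\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathfrak M}
\newcommand{\st}{\mathfrak s}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bj}{\mathbf j}
\newcommand{\ii}{\mathrm i}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\CLE}{CLE}
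\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\hm}{hm}
\DeclareMathOperator{\dist}{dist}
\title{The double-dimer path converges to $\SLE_4$\\
on planar graphs with a maximal origami surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider two independent dimer covers of a weighted planar bipartite
graph, drawn through a t-embedding. Suppose that the origami maps
converge, at any polynomial rate, to a space-like maximal surface. For
embeddings in a quadrilateral we prove that the double-dimer path
converges in law to chordal $\SLE_4$, as a curve in the disk with its
boundary collapsed to a point. The graphs need no symmetry, no
Temperleyan structure, and no bound on degrees or angles. For general
polygons, under a polynomial bound at the boundary, we prove that $2k$
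arms cross an annulus of radii $\rho<r$ with probability
$O((\rho/r)^{k^2/2})$ for every even $k$, up to a polynomially small
error. These are the predicted exponents. It follows that the loops are
tight, and that they converge as curves to nested $\CLE_4$ whenever their
finite-puncture laws converge to those of $\CLE_4$.
\end{abstract}

\section{Introduction}

Let $\GG$ be a finite planar bipartite graph with positive edge weights.
Sample two independent perfect matchings, each with probability
proportional to the product of its weights. An edge is \emph{single} if
exactly one matching uses it. The single edges form the double-dimer
loops. If a white and a black boundary vertex are deleted before the
first matching is sampled, the single edges also contain a path between
these two vertices, the \emph{double-dimer path}. Kenyon predicted that
the path converges to $\SLE_4$ and the loops to $\CLE_4$;
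see~\cite{Schramm,Kenyon}.

The homotopy classes of the loops around finitely many punctures were
identified on the square lattice by Kenyon, Dub\'edat, Basok--Chelkak and
Bai--Wan~\cite{Kenyon,Dubedat,BC,BW}. Such information does not see long
thin excursions, so curve convergence needs separate crossing estimates.
These were obtained for the half-plane in~\cite{HP}, for the biased Aztec
diamond in~\cite{Li1}, and for isoradial double graphs with bounded
angles in~\cite{Li2}. Goel treated square-grid domains
(see~\cite[Section~1.7]{Li2}). The estimates of~\cite{HP,Li1,Li2} rely on
an explicit transfer matrix or on the potential theory of an isoradial
graph.

A general graph has neither. It does have a natural geometry, given by a
t-embedding and its origami map~\cite{KLRR,CLR1,Galashin}. Chelkak,
Laslier and Russkikh proved that, for perfect t-embeddings satisfying
regularity assumptions, the gradients of the height correlations converge
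to those of the Gaussian free field when the origami surface becomes
maximal~\cite{CLR2}. We show that maximality also governs the curves.

\subsection{The embeddings}

A \emph{t-embedding} of $\GG$ is a tiling of a polygon by convex black
and white \emph{tiles}, one for each vertex. Tiles share a side when the
vertices are adjacent, and the length of that side is the edge weight, up
to gauge equivalence. We call the corners of tiles \emph{nodes}. Interior
nodes correspond to bounded faces of $\GG$. At each of them the black
angles must sum to $\pi$, and hence so do the white ones. A
\emph{boundary tile} has a side on the boundary of the polygon. We draw
$\GG$ by joining the center of each tile to the midpoints of its shared
sides.

Folding along all sides defines the \emph{origami map} $O$. It is an
isometry on each tile, preserves orientation on white tiles and reverses
it on black tiles. Write $T$ for the identity map of the polygon. Let $K$
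be a real Kasteleyn matrix whose nonzero entries have the side lengths as
their moduli.

We consider a sequence of t-embeddings in uniformly bounded polygons,
indexed by the number $n\to\infty$ of edges. The polygons eventually
contain each compact subset of a simply connected domain $\Omega$.

\begin{enumerate}[label=\textnormal{(H\arabic*)},leftmargin=*]
\item There is $\gamma>0$ such that $O=O^\infty+O(n^{-\gamma})$ locally
uniformly in $\Omega$, where the graph of $O^\infty$ is a space-like
maximal surface. This means that, for an orientation-preserving
diffeomorphism $\psi$ from the unit disk $\DD$ onto $\Omega$, the map
$(\psi,O^\infty\circ\psi)$ is harmonic, and the pullback of
$|dT|^2-|dO|^2$ is a positive multiple of $|dz|^2$.
\item There is $C$ such that $|K^{-1}(b,w)|\le n^C$ for all boundary
tiles $b,w$.
\item The polygon is a fixed convex quadrilateral $\overline\Omega$. Its
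four sides are sides of tiles $w_1,b_1,w_2,b_2$, in cyclic order. The map
$(\psi,O^\infty\circ\psi)$ is the Poisson integral of a step function that
takes the four corner values of $(T,O^\infty)$ on four consecutive arcs.
\end{enumerate}

Conditions (H1) and (H3) imply (H2) (Lemma~\ref{lem:four}). Every
nondegenerate weighted graph with an outer face of degree four has a
t-embedding in any prescribed convex quadrilateral, after vertices of
degree two are contracted~\cite{KLRR}. The uniform Aztec diamond is the
model case of (H3)~\cite{CR,BNR}. On the square lattice, (H1) holds with
$O^\infty$ constant.

\subsection{The curve topology and main theorems}

Transport all curves to $\DD$ by $\psi^{-1}$, and send the complement of
$\Omega$ to one point $\partial$. On the sphere $\DD\cup\{\partial\}$ use
the metric
\[
 d(z,z')=\min\{|z-z'|,\ 2-|z|-|z'|\},\qquad |\partial|=1 .
\]
Curves are compared in the Fr\'echet distance for $d$, and loops are taken
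up to reversal. Two loop collections are within $\varepsilon$ if a
partial pairing matches loops within $\varepsilon$ and leaves unmatched
only loops of diameter at most $2\varepsilon$, as in~\cite{Li1}.

Under (H3), let $\eta$ be the double-dimer path from $w_1$ to $b_1$. Let
$x,y\in\partial\DD$ be the jump points that correspond to the sides of
$w_1$ and $b_1$.

\begin{theorem}[The path]\label{thm:sle}
Assume \textup{(H1)} and \textup{(H3)}. Then $\eta$ converges in law to
chordal $\SLE_4$ in $\DD$ from $x$ to $y$.
\end{theorem}

The hypothesis has a probabilistic meaning. By formula~\eqref{eq:passage}
below, the probabilities that the four paths from $w_i$ to $b_j$ pass on
a given side of a node are affine coordinates for $(T,O)$. Thus
Theorem~\ref{thm:sle} says that four one-point functions in a single
domain determine the scaling limit of the curve.

A \emph{traversal} of the annulus $\{\rho<|z'-z|<r\}$ is a subarc of a
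loop that joins the two circles and has its interior in the annulus. Let
$\NN(z;\rho,r)$ be the number of traversals, and put
$\NN(z,r)=\NN(z;r/2,r)$.

\begin{theorem}[Arm estimates]\label{thm:arms}
Assume \textup{(H1)} and \textup{(H2)}. Fix a compact $\mathcal D\subset\DD$,
an even $k\ge2$ and $p\ge1$. There are $C,c>0$ such that, for large $n$,
\[
 \PP\{\NN(z;\rho,r)\ge2k\}\le C(\rho/r)^{k^2/2}+Cn^{-c},
 \qquad \EE\,\NN(z,r)^p\le C,
\]
whenever $B(z,r)\subset\mathcal D$, $r\ge n^{-c}$ and $0<\rho<r$.
\end{theorem}

The Coulomb gas prediction for $j$ arms at $\kappa=4$ is $j^2/8$, which
equals $k^2/2$ for $j=2k$. In particular we obtain the four-arm exponent
$2$ as an upper bound on the probability, with no loss.

For a finite set $S\subset\DD$, the \emph{record} of a loop collection is
the multiset of subsets of $S$ enclosed by its loops, keeping only
subsets with at least two points.

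\begin{theorem}[The loops]\label{thm:cle}
Assume \textup{(H1)} and \textup{(H2)}. The loop collections are tight. If,
for every finite $S$ off the drawn graphs, their records converge in law
to the record of nested $\CLE_4$, then they converge in law to nested
$\CLE_4$.
\end{theorem}

The hypothesis on records is weaker than the convergence of homotopy
classes given by the method of~\cite{Kenyon,Dubedat,BC}. We do not derive
it from (H1). We also prove nothing about pieces of curves that stay in a
vanishing boundary layer, which the metric $d$ ignores.

\subsection{Proof structure}

\paragraph{(A) Discrete holomorphic functions
(Section~\ref{sec:holo}).}
A degree argument bounds the gradient of a discrete holomorphic function
by its primitive, however thin the tiles are. Such functions are then
polynomially close to holomorphic ones.

\paragraph{(B) Marked loops (Section~\ref{sec:marks}).}
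We cut loops at marked edges and integrate along the pieces. The
resulting correlation dominates the arm probability. Given the exterior
of a region, it is a product of two determinants of holomorphic
functions. A polynomial bound on these determinants gives
$\NN\le C\log^4n$ with high probability.

\paragraph{(C) Arm exponents (Sections~\ref{sec:local}--\ref{sec:arms}).}
The polynomial bound may be far larger than the inverse of the
approximation error in (A). We overcome this by choosing, for each
exterior state, a scale on which the determinants grow slowly. The
correlation is then almost harmonic in each variable, and some of its
components almost vanish on diagonals. A Fourier expansion yields the
exponent $k^2/2$.

\paragraph{(D) The limiting curves
(Sections~\ref{sec:loops}--\ref{sec:sle}).}
The four-arm bound excludes thin excursions and backtracking. It also
identifies the boundary values of the left-passage martingale, which
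gives the driving function.

\paragraph{Relation to earlier work.}
Cutting loops outside a region is the idea of~\cite{HP,Li1}. The closest
work is~\cite{Li2}, where a coefficient of an annular polynomial is
bounded through unsigned minors and alternation. Section~\ref{sec:marks}
has the same starting point. The choice of scale in
Section~\ref{sec:local} and the diagonal relations in
Section~\ref{sec:arms} are what give sharp exponents on general graphs.
The reduction of Fourier modes is the one used by Feigin and Stoyanovsky
for level-one currents~\cite{FS}. The gradients in
Section~\ref{sec:holo}, and their H\"older regularity, come
from~\cite{CLR1}; we give proofs because we make no assumption on the
shape of tiles. Section~\ref{sec:loops} adapts~\cite[Section~10]{Li1}.
The product formula for the left-passage probability appears
in~\cite{Russkikh}, Lemma~\ref{lem:max} is a maximum principle of the
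kind found in~\cite{KS}, and the martingale method is that
of~\cite{LSW,SS}.

\subsection{Notation}

Put $\delta=n^{-\gamma}$. All disks lie in a fixed compact set, and $n$
is large. Constants may depend on that set and on the hypotheses. For an
edge $e$, write $w_e,b_e$ for its ends and $K(e)=K(w_e,b_e)$. We write
$Z$ for the partition function, and $Z(v_1,v_2,\dots)$ for the partition
function after the listed vertices are deleted. For a complex number
$z$, put $z^+=z$ and $z^-=\bar z$.

\section{Discrete holomorphic functions}\label{sec:holo}

This section attaches a gradient to each discrete holomorphic function
and compares it with a holomorphic function on the maximal surface. Only
(H1) is used.

\subsection{Primitives and gradients}

Orient each side with its white tile on the left. Choose unit vectors
$p(b),q(w)\in\RR^2=\CC$ such that $dO=\overline{q(w)}{}^{\,2}dT$ on $w$
and $dO=p(b)^2\,d\overline T$ on $b$. Then
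\[
 dT(e)=K(e)\,p(b_e)\,q(w_e),\qquad dO(e)=K(e)\,p(b_e)\,\overline{q(w_e)}
\]
with $K(e)$ real. The angle condition makes $K$ a Kasteleyn
matrix~\cite{KLRR}, and we use this choice of signs. Let $X$ be the real
$2\times2$ matrix function with increments $K(e)p(b_e)q(w_e)\tp$. It is
related to $(T,O)$ by a fixed linear isomorphism, under which
$|dT|^2-|dO|^2=-4\det dX$.

Let $X^\infty$ be the limit of $X$. In the coordinate $z\in\DD$, the
matrix $\partial_zX^\infty$ is holomorphic and has rank one. Hence
\begin{equation}\label{eq:weier}
 dX^\infty=\Re\bigl(f\,g\tp dz\bigr)
\end{equation}
for holomorphic $f,g:\DD\to\CC^2$. Since the surface is space-like, the
two components of $f(z)$ are linearly independent over $\RR$, and so are
those of $g(z)$. By (H1) there are $\kappa<1$ and $r_0>0$ with
\begin{equation}\label{eq:lip}
 |O(\zeta)-O(\zeta')|\le\kappa|\zeta-\zeta'|
 \qquad(C\delta\le|\zeta-\zeta'|\le r_0).
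\end{equation}
In particular, tiles in a compact set have diameter $O(\delta)$.

A real function $F$ on black vertices is \emph{holomorphic} at $w$ if
$(KF)(w)=0$. For a function $G$ on white vertices use $K\tp$. The
coordinates of $p$ and $q$ are holomorphic away from boundary tiles. For
a path $I$ made of sides put
\[
 \int_IFG=\sum_{e\in I}\pm K(e)F(b_e)G(w_e),
\]
with the plus sign when $w_e$ is on the left. This form is closed where
$F$ and $G$ are holomorphic. Triangulate every tile by diagonals and
extend primitives affinely to each triangle, so that $I$ may be any path.

Let $\Phi_F=\int Fq$. On each white triangle there is a unique
\emph{gradient} $a_F\in\RR^2$ with $d\Phi_F=a_F\tp dX$. It satisfies
$a_F\cdot p(b)=F(b)$ for each adjacent black tile $b$. On a black tile we
let $a_F$ be its value on an adjacent white triangle. Define $a_G$ with
the colors exchanged. Then
\begin{equation}\label{eq:product}
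 \int_IFG=\int_Ia_F\tp\,dX\,a_G .
\end{equation}
Put $\|F\|_V=\sup_V|a_F|$. On black tiles $\Phi_F$ is constant or an
orientation-preserving similarity, and on white triangles it has rank at
most one. Its Jacobian is therefore nonnegative.

At an interior node, the derivative of $X$ in a unit direction $\xi$ is
$p(\xi)q(\xi)\tp$, where $\xi=p(\xi)q(\xi)$ and both factors vary
continuously. In a white corner $p$ turns with $\xi$ and $q$ is constant.
In a black corner the roles are exchanged. During a full turn of $\xi$,
each factor turns by $\pi$. The function $a_F\cdot p(\xi)$ is continuous
in $\xi$.

\subsection{Regularity}

In the next two lemmas, disks are taken in the plane of the tiling.

\begin{lemma}[Gradient bound]\label{lem:gradient}
If $F$ is holomorphic on $B(\zeta,r)$ and $C\delta\le r\le r_0$, then
$\|F\|_{B(\zeta,r/2)}\le Cr^{-1}\osc_{B(\zeta,r)}\Phi_F$.
\end{lemma}

\begin{proof}
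Put $R=C_1r^{-1}\osc\Phi_F$. Fix a node $v\in B(\zeta,3r/4)$ and a
generic $c\in\RR^2$ with $|c|>R$.

\emph{The degree.}
The map $\Phi=\Phi_F-c\tp X$ is the primitive attached to $F-c\cdot p$.
In complex notation $c\tp X=(\bar cT+c\overline O)/2$.
By~\eqref{eq:lip}, if $C_1$ is large, then $\Phi-\Phi(v)$ winds once
around $0$ along $\partial B(v,r/4)$. The Jacobian is nonnegative, so a
generic point near $\Phi(v)$ has exactly one preimage in $B(v,r/4)$.

\emph{Sign changes.}
Let $m$ be the number of sign changes of $(a_F-c)\cdot p(\xi)$ during a
turn around $v$. It is odd, and we claim that $m=1$. For a generic unit
vector $\beta$ put $H=\Phi\cdot\beta$ and $H'=\Phi\cdot\beta^\perp$. The
directional derivative of $H$ at $v$ is
$((a_F-c)\cdot p(\xi))(\beta\cdot q(\xi))$, which changes sign $m+1$
times. The same count at the other nodes shows that $H$ has no local
extremum.

Suppose $m\ge3$. Then $H>H(v)$ in two sectors at $v$. They lie in
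different components of $\{H>H(v)\}\cap B(v,r/4)$, since otherwise $H$
would have a local minimum between them. For $t$ slightly above $H(v)$,
two different arcs of $\{H=t\}$ therefore pass close to $v$. Both ends of
each arc lie on the circle, where $H'$ is bounded away from $H'(v)$. By
the sign of the Jacobian, $H'$ is monotone along each arc. So both arcs
contain preimages of all points with $H=t$ and $H'$ near $H'(v)$. This
contradicts the first step.

\emph{The polygon of gradients.}
Join the successive values of $a_F$ on the white triangles around $v$ to
form a closed polygon. Follow $\arg(a_F-c)-\arg p(\xi)$ through one turn.
Inside a white triangle it decreases. Along a side of the polygon,
$(a_F-c)\cdot p$ is a nonzero constant, so it does not cross
$\pi/2+\pi\mathbb Z$. The winding number of the polygon around $c$ is
thus $(1-m)/2=0$.

Each nonzero side of the polygon is orthogonal to the current value of
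$p(\xi)$. These values are distinct modulo $\pi$, so no two sides are
parallel and the winding number jumps across each of them. Every nonzero
side therefore lies in $\{|c|\le R\}$. Moving from node to node, we find
that either $|a_F|\le R$ on $B(\zeta,r/2)$ or $a_F$ is constant there. In
the second case $\Phi_F-a_F\tp X$ is constant and~\eqref{eq:lip} gives
the bound.
\end{proof}

\begin{lemma}[H\"older bound]\label{lem:holder}
There is $\alpha_0>0$ such that
$\osc_{B(\zeta,s)}a_F\le C(s/r)^{\alpha_0}\|F\|_{B(\zeta,r)}$ whenever $F$
is holomorphic on $B(\zeta,r)$ and $C\delta\le s\le r$.
\end{lemma}

\begin{proof}
It suffices to find $\theta>0$ such that passing from radius $r$ to
$\theta r$ halves the oscillation when $r$ and $\delta/r$ are small.
Otherwise take counterexamples with $r,\delta/r\to0$. Subtract $c\cdot p$
and multiply by a constant, so that $|a_F|\le1$ and the oscillation on
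the smaller disk exceeds $1/2$. Rescale to $r=1$. Along a subsequence,
$X$ tends to $\Re(fg\tp z)$ with $f,g$ constant, and $\Phi_F$ tends to a
Lipschitz map $\Phi$.

Jacobians are weakly continuous, so $\Phi-c\tp X$ has nonnegative
Jacobian almost everywhere for all $c$. Write $\Phi=\Re(\phi g)$ with
$\phi$ complex. The Jacobian of $\phi-(c\cdot f)z$ has a sign independent
of $c$, and large $c$ shows that it is nonnegative. At a point of
differentiability choose $c\cdot f=\partial\phi$. This gives
$-|\bar\partial\phi|^2\ge0$, so $\phi$ is holomorphic. On the disk of
radius $2\theta$, the map $\Phi$ is then within $C\theta^2$ of some
$c\tp X+\mathrm{const}$. Lemma~\ref{lem:gradient} gives
$|a_F-c|\le C\theta$ on the disk of radius $\theta$, a contradiction for
small $\theta$.
\end{proof}

The map $\psi$ is bi-Lipschitz on compact sets. By covering, both lemmas
hold for disks in $\DD$, where we work from now on.

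\begin{lemma}[Approximation]\label{lem:approx}
There is $\alpha>0$ with the following property. If $F$ is holomorphic on
$B(z,r)$ and $r\ge\delta^{1/2}$, then some holomorphic function $\phi_F$
satisfies $|a_F\cdot f-\phi_F|\le Cn^{-\alpha}\|F\|_{B(z,r)}$ on
$B(z,r/2)$. The same holds for $a_G\cdot g$.
\end{lemma}

\begin{proof}
Rescale to $r=1$ and $\|F\|=1$, and put $\delta'=\delta/r$. For an
$\RR^2$-valued test function $\chi$ we have $\int a_F\tp dX\wedge d\chi=0$.
Mollify $a_F$ at scale $s=\sqrt{\delta'}$, and replace $X$ by $X^\infty$
after an integration by parts. By Lemma~\ref{lem:holder},
\[
 \Bigl|\Re\int(a_F\cdot f)\,dz\wedge d(g\cdot\chi)\Bigr|
 \le C(s^{\alpha_0}+\delta'/s)\|\nabla\chi\|_{L^1}.
\]
The function $g\cdot\chi$ is an arbitrary complex test function. Take it
to be a cutoff times the Cauchy kernel mollified at scale $s$, with its
pole in $B(z,1/2)$. Then $\|\nabla\chi\|_{L^1}\le C\log(1/s)$. The
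derivative of the kernel produces the mollification of $a_F\cdot f$ at
the pole. The derivative of the cutoff produces a holomorphic function of
the pole. Lemma~\ref{lem:holder} removes the mollification.
\end{proof}

\section{Marked loops and a logarithmic bound}\label{sec:marks}

We define the correlation that counts traversals and decompose it
according to the exterior of a region. A first, rough estimate follows
from the antisymmetry of the terms.

\subsection{The correlation}

Call a node odd if an odd number of loops surround it, and orient every
loop with its odd nodes on the left. For an oriented subpath $\beta$ of a
loop and a path $I$ made of sides, let $\iota_I(\beta)$ be the number of
crossings of $I$ from left to right minus the number from right to left.

\begin{definition}[Markings]
A \emph{marking} of order $\nu$ assigns to each unlabelled superposition
$\omega$ a family $\MM(\omega)$ of $\nu$-element sets of single edges.
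Removing the edges of $\mathbf m\in\MM$ cuts $\ell(\mathbf m)$ loops into
$\nu$ \emph{connecting paths} $\beta_1,\dots,\beta_\nu$. For paths $I_i$
away from the marks put
\begin{equation}\label{eq:Q}
 Q(I_1,\dots,I_\nu)=\EE\sum_{\mathbf m\in\MM}2^{-\ell(\mathbf m)}
 \sum_{\pi\in\mathfrak S_\nu}\prod_{i=1}^\nu\iota_{I_i}(\beta_{\pi(i)}).
\end{equation}
\end{definition}

The form $Q$ is symmetric and is closed in each variable. We extend it to
all paths by affine interpolation.

Fix an even $k$ and radii $\rho<\rho'<r'<r$ about a point $z$, with gaps
much larger than $\delta$. Choose by a fixed rule one edge inside each
traversal of the annulus $(\rho,\rho')$ and one inside each traversal of
$(r',r)$. The \emph{annular marking} consists of all sets of $k$ inner
and $k$ outer chosen edges. Its order is $\nu=2k$.

\begin{lemma}[Positivity]\label{lem:positive}
For the annular marking and a circle $\mathcal C$ midway between radii
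$\rho'$ and $r'$,
\[
 Q(\mathcal C,\dots,\mathcal C)\ge(2k)!\,2^{-k}\,\PP\{\NN(z;\rho,r)\ge2k\}.
\]
\end{lemma}

\begin{proof}
A connecting path has index zero on $\mathcal C$ if its two marks are on
the same side. Outward and inward paths have opposite indices $\pm1$. A
term of~\eqref{eq:Q} is thus nonzero only if inner and outer marks
alternate on every cut loop, and then the product is $(-1)^k=1$. If there
are $2k$ traversals, then $k$ of them run outward. Taking the first inner
and the last outer chosen edge on each gives an alternating set, with
$\ell(\mathbf m)\le k$.
\end{proof}

\subsection{Exterior states}

Let $U$ be a closed annulus or a union of disjoint closed disks. Let
$V\subset U$ be a concentric annulus or union of concentric disks, at
distance at least $c\delta^{1/2}$ from $\partial U$. An edge is
\emph{internal} if both its tiles meet $U$, and \emph{external}
otherwise. An \emph{arc} is a maximal subpath of internal edges in a loop
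that also has external edges.

A marking is \emph{exterior} if it is determined by the external edges of
$\omega$ and its marks are at distance at least $C\delta$ from $U$. If
$U$ is an annulus, we also require each set of marks to have an even
number of elements in the hole.

For $\bF=F_1\wedge\dots\wedge F_\nu$ and $\bG=G_1\wedge\dots\wedge G_\nu$ put
\begin{align*}
 Q_{\bF,\bG}(I_1,\dots,I_\nu)&=\sum_{\pi,\pi'}\sgn\pi\,\sgn\pi'
      \prod_i\int_{I_i}F_{\pi(i)}G_{\pi'(i)},\\
 \|\bF\|_V&=\sup\bigl\{|\det(a_{F_j}(z_i)\cdot u_i)|:
       z_i\in V,\ |u_i|=1\bigr\}.
\end{align*}
Write $|Q|_V$ for the supremum of a form over paths in $V$, when $V$ is a
union of disks. If $\|\bF\|_V=1$, we can choose the factors with
$\|F_j\|_V\le1$: take the basis dual to $\nu$ functionals that attain the
supremum. We call this a \emph{dual basis}.

\begin{proposition}[Decomposition]\label{prop:decomp}
For an exterior marking of order $\nu\le n$, the form $Q$ on paths in $V$
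is a sum of forms $Q_\st=Q_{\bF_\st,\bG_\st}$, with factors holomorphic
on the tiles contained in $U$. The \emph{state} $\st$ consists of the
marks and two partial matchings of external edges. The states with a
given unlabelled exterior add up to its contribution to~\eqref{eq:Q}.
Moreover,
\begin{equation}\label{eq:apriori}
 \sum_\st\|\bF_\st\|_V\|\bG_\st\|_V\le n^{C\nu},
\end{equation}
with $C$ independent of $\nu$. If $U$ is a union of disks and the paths
are assigned to the disks, then $\bF_\st$, $\bG_\st$ and $Q_\st$ factor
over the disks, and
\begin{equation}\label{eq:diag}
 \sum_\st|Q_\st|_V\le\nu!\,\EE\bigl[|\MM|\,A^\nu\bigr],
\end{equation}
where $A$ is the number of arcs that come within $C\delta$ of $V$.
\end{proposition}

\begin{proof}
\emph{The determinant.}
Attach a $2\times2$ matrix $\varphi_e$ to each edge, and let $\varphi_e^*$
be its adjugate. Kenyon's identity~\cite{Kenyon} reads
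\begin{equation}\label{eq:kenyon}
 \det\bigl(K(e)\varphi_e\bigr)=\sum_\omega\mathrm{wt}(\omega)
 \prod_{e\text{ doubled}}\det\varphi_e
 \prod_{\text{loops}}\Tr\bigl(\varphi_{e_1}\varphi_{e_2}^*\varphi_{e_3}\cdots\bigr).
\end{equation}
Here $\mathrm{wt}$ is the product of the edge weights with multiplicity,
and $e_1$ is traversed from white to black. The identity extends from
$\mathrm{SL}_2$ to all matrices by homogeneity. It is polynomial in the
weights, so it holds separately for each unlabelled exterior.

Let $E_+$ and $E_-$ be the upper and lower nilpotent matrix units. Put
$\varphi_e=1+\sum_i\pm t_iE_+$ on the sides of the paths $I_i$, and
$\varphi_e=1\pm s_eE_-$ on the marks. On a mark take the plus sign if its
loop runs from white to black. These signs are determined by the external
edges. For an annulus they are determined only up to a common change in
the hole, which does not affect their product.

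Extract the coefficient of $\prod t_i\prod s_e$. Since
$\Tr\prod_jE_-(1+x_jE_+)=\prod_jx_j$, and an unmarked loop has trace $2$,
the right side of~\eqref{eq:kenyon} gives the contribution to $Z^2Q$. On
the left we get a sum over edges $e_i\in I_i$ of $\prod\pm K(e_i)$ times
two scalar minors of $K$. One omits the vertices $b_{e_i}$ and the white
ends of the marks. The other omits the $w_{e_i}$ and the black ends of
the marks. Both carry the weights of the marks as a common factor.

\emph{The states.}
Expand both minors in their external edges. For a fixed state, the first
minor becomes a maximal minor of a submatrix of $K$ that has $\nu$ more
columns than rows. As a function of the omitted columns
$b_{e_1},\dots,b_{e_\nu}$, it is zero or the exterior product of a basis
of the kernel. Absorbing the constant factors, we obtain $\bF_\st$. The
second minor gives $\bG_\st$. For a union of disks both submatrices are
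block diagonal, which gives the factorization.

\emph{Proof of~\eqref{eq:diag}.}
To isolate one state, put diagonal matrices of indeterminates on the
unmarked external edges in~\eqref{eq:kenyon}. The traces then expand over
the two colors of these edges. On each connecting path the color switches
exactly once, on an arc that carries $E_+$. The index of an arc on a path
in a disk has modulus at most one. Given $\omega$ and the marks, there
are at most $A^\nu$ choices of switching arcs and two colorings of each
unmarked loop. This proves~\eqref{eq:diag}.

\emph{Reduction of~\eqref{eq:apriori} to partition functions.}
Let $[\bF]$ be the maximum of
$|\bF(b_{e_1},\dots,b_{e_\nu})|\prod|K(e_i)|$ over edges well inside $U$.
If $[\bF]=1$, a dual basis for these functionals has
$\osc\Phi_{F_j}\le2n$. Lemma~\ref{lem:gradient} then gives
$\|\bF\|_V\le n^{C\nu}[\bF]$. There are at most $n^{3\nu}$ choices of
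edges $e_i,e_i'$ and marks $m_i$. It therefore suffices to show, for each
choice, that
\begin{equation}\label{eq:unsigned}
 Z\bigl((b_{e_i}),(w_{m_i})\bigr)\,Z\bigl((b_{m_i}),(w_{e_i'})\bigr)
 \prod_i|K(e_i)K(e_i')K(m_i)|\le n^{C\nu}Z^2 .
\end{equation}

The vectors $Kp$ and $K\tp q$ are bounded and supported on boundary
tiles. Applying $K^{-1}$ gives
\begin{equation}\label{eq:one}
 1=|q(w)|\le C\sum_{b\text{ boundary}}\frac{Z(b,w)}Z,\qquad
 1=|p(b)|\le C\sum_{w\text{ boundary}}\frac{Z(b,w)}Z .
\end{equation}
Let $\GG^+$ be $\GG$ with an extra edge of weight $n^{-C_1}$ between each
black and each white boundary vertex. Deleting boundary vertices creates
no bounded face, so their partition functions are $Z$ times minors of
$K^{-1}$, up to sign. By (H2), $Z(\GG^+)\le2Z$ if $C_1$ is large.

\emph{Switching.}
Multiply the left side of~\eqref{eq:unsigned} by the first bound
of~\eqref{eq:one} at each $w_{e_i}$, and by the second at each
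$b_{e_i'}$. Fix the boundary vertices in these sums and join them in
pairs by $\nu$ extra edges, at a cost $n^{C_1\nu}$. We now sum over
$J=2\nu+2$ partial matchings, together with $4\nu$ fixed uncolored edges.
Their union is a $J$-regular bipartite multigraph.

Color the fixed edges one at a time, as in K\H{o}nig's theorem. For an
edge $bw$, let matching $i$ miss $b$ and matching $j$ miss $w$. Exchange
$i$ and $j$ on the alternating path starting at $b$. By parity this path
does not reach $w$, so $bw$ can be added to matching $j$. The step
preserves weights and is invertible given $(i,j)$. The sum is therefore
at most $J^{8\nu}Z(\GG^+)^J$, which proves~\eqref{eq:unsigned}.
\end{proof}

\begin{proposition}[Logarithmic bound]\label{prop:log}
For $r\ge\delta^{1/2}$ we have
$\PP\{\NN(z,r)>C\log^4n\}\le e^{-\log^2n}$. In particular,
$\EE\,\NN(z,r)^p\le C_p\log^{4p}n$.
\end{proposition}

\begin{proof}
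Use an annular marking, with $U$ and $V$ annuli of width comparable to
$r$ between the marks. Put $L=\lceil\log^2n\rceil$ and $s=cr/L$. Suppose
that $a_F$ vanishes on a $\theta s$-net of $V$. This imposes $D\le CL^2$
linear conditions. If $\theta$ is a small constant, then
Lemma~\ref{lem:holder} shows that shrinking an annulus in $V$ by $s$
halves the supremum of $|a_F|$. After $L$ steps we obtain
$\|F\|_{\mathcal C}\le2^{-L}\|F\|_V$ on the middle circle $\mathcal C$.

Take $k$ even with $2D\le\nu=2k\le2D+4$. We have
$Q_\st(\mathcal C,\dots,\mathcal C)=\nu!\det(\int_{\mathcal C}F_iG_j)$.
Normalize both exterior products and use dual bases.
By~\eqref{eq:product}, all singular values of this matrix are at most
$C\nu$, and all but $D$ of them are at most $C\nu2^{-L}$.
Lemma~\ref{lem:positive} and~\eqref{eq:apriori} give
$\PP\{\NN(z,r)\ge\nu\}\le n^{C\nu}2^{-L\nu/2}$. The moment bound follows
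because $\NN\le n$.
\end{proof}

\section{Local harmonicity}\label{sec:local}

We now show that $Q$ is close to a continuum form. Summing the errors of
Lemma~\ref{lem:approx} against~\eqref{eq:apriori} would lose too much.
Instead we bound the error in each state by $|Q_\st|$ itself, which can
be summed by~\eqref{eq:diag}.

Let $\mathcal S$ be the class of forms
$\sum_{s\in\{+,-\}^\nu}Q^s(z_1,\dots,z_\nu)\,dz_1^{s_1}\otimes\dots\otimes dz_\nu^{s_\nu}$
such that $Q^s$ is holomorphic in each $z_i^{s_i}$ and
\begin{equation}\label{eq:vanish}
 Q^s=0\qquad\text{when }z_i=z_j\text{ and }s_i=s_j\text{ for some }i\ne j.
\end{equation}
This class is linear and conformally invariant. It is stable under
products over disjoint disks.

\begin{lemma}[One state]\label{lem:state}
Fix $\nu$ and $m$. There are $\theta,c,C>0$ with the following property.
Let $\bF,\bG$ have factors holomorphic on a disk $B_\rho$ of radius
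$\rho\ge\delta^{1/3}$, and put $Q=Q_{\bF,\bG}$. Then some
$\widehat Q\in\mathcal S$ satisfies
\[
 |Q-\widehat Q|_{B_{\theta\rho}}
 \le Cn^{-c}|Q|_{B_\rho}+Cn^{-m}\|\bF\|_{B_\rho}\|\bG\|_{B_\rho}.
\]
\end{lemma}

\begin{proof}
\emph{A scale of slow growth.}
Let $\varepsilon>0$ be small in terms of $\alpha$ and $\nu$. Put
$J=\lceil m/\varepsilon\rceil$ and $\theta=8^{-J}$. Follow the product
$\|\bF\|\,\|\bG\|$ along the radii $8^{-j}\rho$, $0\le j\le J$. If it
drops by a factor $n^\varepsilon$ at every step, take $\widehat Q=0$.
Otherwise there is $r\ge8\theta\rho$ for which, after normalization,
\[
 \|\bF\|_{B_r}=\|\bG\|_{B_r}=1,\qquad
 \|\bF\|_{B_{r/8}},\ \|\bG\|_{B_{r/8}}\ge n^{-\varepsilon}.
\]

\emph{The continuum form.}
Choose dual bases on $B_r$ and apply Lemma~\ref{lem:approx}.
In~\eqref{eq:product}, replace the gradients by their smooth
approximations, and then replace $X$ by $X^\infty$ after an integration
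by parts. For paths in $B_{r/3}$ this gives
\[
 \int F_iG_j=\Re\int\phi_{F_i}\phi_{G_j}\,dz+O(n^{-\alpha}r),
\]
after decreasing $\alpha$ if necessary. Hence
$|Q-\widehat Q|_{B_{r/3}}\le Cn^{-\alpha}r^\nu$, where
\[
 \widehat Q^s=2^{-\nu}\mathsf F^s\mathsf G^s,\qquad
 \mathsf F^s=\det\bigl(\phi_{F_j}(z_i)^{s_i}\bigr),\qquad
 \mathsf G^s=\det\bigl(\phi_{G_j}(z_i)^{s_i}\bigr).
\]
This form belongs to $\mathcal S$. It remains to bound it from below.

\emph{A common large component.}
Let $\Gamma$ be the Hermitian Gram matrix of the $\phi_{F_j}$ for
normalized area on $B_{r/6}$. Point evaluations in $B_{r/8}$ are bounded
in this norm, so $\det\Re\Gamma\ge cn^{-2\varepsilon}$. By Andr\'eief's
identity,
\[
 \sum_st^{\#\{i:s_i=+\}}\|\mathsf F^s\|_{L^2}^2
 =\nu!\,\det(t\Gamma+\overline\Gamma).
\]
Relative to $\Re\Gamma$, the matrix $\ii\,\Im\Gamma$ has eigenvalues in
pairs $\pm\lambda\in[-1,1]$, with an additional zero if $\nu$ is odd.
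Each pair contributes the factor
\[
 \bigl((1+\lambda)t+1-\lambda\bigr)\bigl((1-\lambda)t+1+\lambda\bigr).
\]
Its coefficients are nonnegative and the middle one is at least $2$. For
any $s$ with $\lfloor\nu/2\rfloor$ plus signs, we conclude that
$|\mathsf F^s|\ge cn^{-\varepsilon}$ somewhere in $B_{r/6}^\nu$. The same
$s$ works for $\mathsf G^s$.

\emph{The product.}
On $B_{r/2}^\nu$, the function $\log(C/|\mathsf F^s|)$ is nonnegative and
superharmonic in each variable. Average it over the polydisk of radius
$r/3$ about the point just found. This polydisk contains $B_{r/6}^\nu$,
so the average over $B_{r/6}^\nu$ is at most
$4^\nu\varepsilon\log n+C$. The same holds for $\mathsf G^s$. Therefore
$|\mathsf F^s\mathsf G^s|\ge cn^{-2\cdot4^\nu\varepsilon}$ somewhere in
$B_{r/6}^\nu$. Cauchy's estimate for the primitive gives
$|\widehat Q|_{B_{r/3}}\ge cr^\nu n^{-\alpha/2}$ if $\varepsilon$ is
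small. The error $Cn^{-\alpha}r^\nu$ is thus at most
$Cn^{-\alpha/2}|Q|_{B_\rho}$.
\end{proof}

\begin{proposition}[Sum over states]\label{prop:local}
Fix $\nu$. Let $U$ be a union of at most $\nu$ disjoint disks
$B(z_l,3\rho_l)$ with $\rho_l\ge\delta^{1/3}$, and assign each of the
$\nu$ variables to one disk. Consider an exterior marking with
$\EE|\MM|^2\le(\log n)^C$. There are constants $\theta,c>0$ and forms
$\widehat Q_\st\in\mathcal S$ such that, on paths in the disks
$B(z_l,\theta\rho_l)$,
\[
 \sum_\st|Q_\st-\widehat Q_\st|\le n^{-c}.
\]
\end{proposition}

\begin{proof}
Take $V=\bigcup B(z_l,\rho_l)$ and apply Lemma~\ref{lem:state} to each
factor of $Q_\st$. The total error is at most
\[
 Cn^{-c}\sum_\st|Q_\st|_V+Cn^{-m}\sum_\st\|\bF_\st\|_V\|\bG_\st\|_V .
\]
Each arc in~\eqref{eq:diag} traverses an annulus of fixed ratio around
some $z_l$. By Proposition~\ref{prop:log}, the first sum is bounded by a
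power of $\log n$. For the second use~\eqref{eq:apriori} and take $m$
large.
\end{proof}

\section{The arm exponents}\label{sec:arms}

On a long annulus, each nonzero Fourier mode of a holomorphic function is
small at the middle circle. The relation~\eqref{eq:vanish} expresses the
period of $Q$ through modes of total size at least $k^2$.

\begin{proposition}\label{prop:modes}
Fix an even $k$. For $\delta^{1/4}\le\rho<r$,
\begin{equation}\label{eq:modes}
 \PP\{\NN(z;\rho,r)\ge2k\}\le CW(\rho/r)^{k^2/2}+Cn^{-c},
\end{equation}
where $W$ is the supremum of $1+\EE\,\NN(z',r')^{4k}$ over disks
$B(z',r')\subset B(z,r)$ with $r'\ge\rho/10$.
\end{proposition}

\begin{proof}
We may assume $r\ge1000\rho$. Use the annular marking with $\rho'=2\rho$
and $r'=r/2$. It has order $\nu=2k$ and
$|\MM|\le\NN(z,2\rho)^k\NN(z,r)^k$.

\emph{Smoothing.}
Use the cylinder coordinate
$u=t+\ii\vartheta=\log((z'-z)/\sqrt{\rho r})$ for $|t|\le\ell$, where
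$\ell=\frac12\log(r/64\rho)\ge1$. Average $Q$ over translations of each
variable, with a smooth radial kernel of small fixed radius. This gives a
smooth symmetric form with components $Q^s(u_1,\dots,u_\nu)$ and with the
same periods.

For a path $I$ in a small disk, $\sum_j|\iota_I(\beta_j)|$ is at most the
number of traversals of a surrounding annulus. By~\eqref{eq:Q} and
H\"older's inequality, $|Q^s|\le CW$.

Any $\nu$ points of the cylinder can be covered by disks of radius
$\theta\rho_*/4$ whose enlargements to radius $4\rho_*$ are disjoint,
with $\rho_*\le1/100$ bounded below in terms of $\theta$ and $\nu$. To
see this, increase the scale whenever two enlargements meet, and merge
them. Proposition~\ref{prop:local} therefore applies near every point, on
a polydisk of fixed size. Averaging does not change a form in
$\mathcal S$. So the Cauchy--Riemann equations and~\eqref{eq:vanish} hold
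for $Q^s$ up to errors $O(n^{-c})$, together with any fixed number of
derivatives.

\emph{Decay of modes.}
Fix $s$, and let $Q(\bj)$, $\bj\in\mathbb Z^\nu$, be the coefficient of
$\exp(\ii\sum s_ij_i\vartheta_i)$ in $Q^s$ at $t_1=\dots=t_\nu=0$. As a
function of $t_i$, this coefficient solves $\partial_{t_i}Q=j_iQ$ up to
the error. Integrating from $t_i=\ell\sgn j_i$ gives
\begin{equation}\label{eq:decay}
 |Q(\bj)|\le CWe^{-\ell|\bj|_1}+C\ell n^{-c}(1+|\bj|_1)^{-\nu-1}.
\end{equation}
The modes with $|\bj|_1\ge k^2$ thus have total modulus at most
$CWe^{-\ell k^2}+C\ell n^{-c}$.

\emph{The low modes.}
If $s_i=s_l$, then~\eqref{eq:vanish} gives
\begin{equation}\label{eq:relation}
 \sum_{m\in\mathbb Z}Q(\dots,j_i+m,\dots,j_l-m,\dots)=O(n^{-c}).
\end{equation}
Suppose also that $|j_i-j_l|\le1$. By symmetry, one or two terms
of~\eqref{eq:relation} equal $Q(\bj)$. All other terms have a strictly
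larger sum of squares of indices.

Now $h$ integers that differ pairwise by at least $2$ have absolute
values summing to at least $\lfloor h^2/2\rfloor$. Since $k$ is even,
\[
 \lfloor h^2/2\rfloor+\lfloor(2k-h)^2/2\rfloor\ge k^2\qquad(0\le h\le2k).
\]
So every $\bj$ with $|\bj|_1<k^2$ has a pair $i,l$ as above. There are
finitely many such $\bj$. Descending induction on the sum of squares
gives $|Q(\mathbf 0)|\le CWe^{-\ell k^2}+C\ell n^{-c}$.

The period of $Q$ on the circle $t=0$ is a fixed linear combination of
the zero modes of its components. Lemma~\ref{lem:positive} completes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arms}]
\emph{Moments.}
Take an even $k\ge10$ and a disk $B_*$ of radius $r_*\ge\delta^{1/5}$. Put
\[
 \Lambda=\sup\Bigl\{\frac r{r_*}\EE\,\NN(z,r)^{4k}:
   B(z,r)\subset B_*,\ r\ge\delta^{1/2}\Bigr\}<\infty .
\]
By Proposition~\ref{prop:log}, disks with $r\le r_*\log^{-16k}n$
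contribute at most $C$. Consider a larger disk and an integer $m$ with
$m_0\le m\le C\log^4n$. Cover the circle of radius $3r/4$ by at most
$m/k$ disks of radius $\rho=Ckr/m$. If $\NN(z,r)\ge m$, one of them, with
center $z'$, meets $k$ traversals. Then $\NN(z';\rho,r/4)\ge2k$.
In~\eqref{eq:modes} we have $W\le1+Cm\Lambda r_*/r$. Summing over $z'$
and $m$ gives
\[
 \frac r{r_*}\EE\,\NN(z,r)^{4k}
 \le C+m_0^{4k}+C\Lambda\sum_{m\ge m_0}m^{4k+1-k^2/2}.
\]
The series converges. For large fixed $m_0$ the last term is at most
$\Lambda/2$, so $\Lambda\le C$. This proves the moment bound for every
$p$.

\emph{Arms.}
For any even $k$ and $\rho\ge\delta^{1/6}$, we now have $W\le C$
in~\eqref{eq:modes}. For smaller $\rho$ use monotonicity in $\rho$ and
take $r\ge\delta^{1/12}$.
\end{proof}

\section{Limits of loops}\label{sec:loops}

The moment bound gives tightness. The four-arm bound then shows that a
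limiting curve is determined by the points it separates.

A subarc of $d$-diameter at least $\varepsilon$ traverses one of finitely
many fixed annuli in $\DD$. By Theorem~\ref{thm:arms}, the maximal number
of disjoint such subarcs is tight. Record the successive points at which
each curve has moved by $\varepsilon$, and round them to a finite net.
With high probability this places the collection within $C\varepsilon$ of
a finite set of collections. The loop collections are therefore tight,
as in~\cite{AB} and~\cite[Section~10]{Li1}.

Translate the dyadic grids so that their vertices, the \emph{probes},
avoid all drawn graphs. Call the grid lines \emph{test lines}. For each
curve record its \emph{indicator}, which tells on which side each probe
lies. Order the loops by $d$-diameter. Along a subsequence we can couple
so that each loop converges uniformly, in a suitable parametrization, and
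each value of each indicator is eventually constant. The next lemma also
applies to the path $\eta$ (Section~\ref{sec:sle}).

A \emph{passage} through $z$ is a parameter interval on which a curve
visits $z$ and whose endpoints are not mapped to $z$.

\begin{lemma}[Limiting curves]\label{lem:limit}
Almost surely the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item No point of $\DD$ on a test line has two passages with disjoint
interiors. In particular, a limiting curve is monotone while it runs in
a simple arc in $\DD$, and it does not pass twice along such an arc.
\item If a limiting curve has a nonconstant subarc in an open disk
$B\subset\DD$, then its indicator is not constant on the probes in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a compact segment of a test line in $\DD$ and a rational $r>0$.
Divide the segment into dyadic cells of length $h$. By
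Theorem~\ref{thm:arms}, the probability that four arms join the
$h$-neighborhood of some cell to distance $r$ is at most $C_rh+o(1)$. By
Fatou's lemma, almost surely there is no segment and no $r$ for which
this happens for all small $h$ and, given $h$, all large $n$.

Two passages through a point of a test line would produce exactly this
event. A curve that backtracks in a simple arc covers a subarc twice, and
that subarc crosses a test line. This proves~(i).

For (ii), choose a test line that separates two points of the subarc. For
small $h$ and large $n$, the discrete subarc between them has nonzero
index on some cell in $B$. If the two ends of that cell have the same
indicator, the whole curve has index zero there. The rest of the curve
then meets the cell as well, which gives four arms to a fixed distance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cle}]
\emph{Records.}
A loop of small $d$-diameter that encloses two given probes lies near
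$\partial$, and so encloses all probes in a large disk. A loop of
$\CLE_4$ is unlikely to enclose a large and dense finite set of probes.
By the hypothesis, such loops are therefore absent with probability close
to one. Hence, for each finite set of probes, the indicators of the
nonconstant limiting loops have the same record in law as nested
$\CLE_4$.

Only finitely many of these loops enclose a given pair of probes. The
records therefore determine the multiset of all enclosed probe sets with
at least two elements. By Lemma~\ref{lem:limit}(ii), applied in two
disjoint disks, every nonconstant limiting loop encloses at least two
probes. We can thus couple the limit with nested $\CLE_4$ so that the
loops of the two ensembles correspond bijectively and enclose the same
probes.

\emph{Curves.}
Let a limiting loop correspond to the $\CLE_4$ loop $\mathcal L$. Its
indicator is locally constant off $\mathcal L$. By
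Lemma~\ref{lem:limit}(ii), its trace lies in $\mathcal L\cup\{\partial\}$,
and by connectedness it lies in $\mathcal L$. It winds once around a
probe inside $\mathcal L$, so it has degree $\pm1$. By
Lemma~\ref{lem:limit}(i) it is monotone. It is therefore a
parametrization of $\mathcal L$.
\end{proof}

\section{Convergence of the path}\label{sec:sle}

Assume (H1) and (H3). We show that the conditional left-passage
probability is asymptotically the harmonic measure of the left boundary.
Since we have no estimates near $\partial\DD$, we start the Loewner
evolution only after the path has entered a smaller disk.

\subsection{The left-passage probability}

Let $v_0$ be the corner between the sides of $w_1$ and $b_1$. Call the
side of $\eta$ that contains $v_0$ its left side, and let $\chi(z)$ be
the indicator of that side. Let $\hm$ be the harmonic measure of the arc
of $\partial\DD$ that corresponds to $v_0$. Its endpoints are $x$ and $y$.

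\begin{lemma}\label{lem:four}
The numbers $|K^{-1}(b_j,w_i)|$ are bounded away from $0$ and $\infty$.
Moreover, $\EE\chi\to\hm$ locally uniformly in $\DD$.
\end{lemma}

\begin{proof}
The origami maps are $1$-Lipschitz, so they converge uniformly on
$\overline\Omega$. Put $s_i=(Kp)(w_i)$. The increment of $X$ along the
outer side of $w_i$ is $\pm s_iq(w_i)\tp$. Along the outer side of $b_j$
it has rank one, with column direction $p(b_j)$.

Map $\DD$ to the half-plane, with finite jump points $x_1,\dots,x_4$. By
(H3), $\ii\,\partial_zX^\infty\prod(z-x_l)$ is a real matrix polynomial
of degree at most two. Its determinant vanishes, so it equals
$U(z)V(z)\tp$ for real vector polynomials $U,V$. By the independence
in~\eqref{eq:weier}, neither has a constant direction. Both therefore
have degree one, and take pairwise independent values at the $x_l$. The
jump at $x_l$ is a nonzero multiple of $U(x_l)V(x_l)\tp$. Hence
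$s_1,s_2,p(b_1),p(b_2)$ are bounded and pairwise uniformly independent.
The first claim follows from $p=\sum_iK^{-1}(\cdot,w_i)s_i$. The
corresponding statement holds for $q$.

The loops have symmetric orientations. So the increment of $\EE\chi$
across an edge is the difference of its probabilities in the two
matchings, up to sign. Jacobi's identity gives
\begin{equation}\label{eq:passage}
 \EE\chi=\mathrm{const}\pm\frac1{K^{-1}(b_1,w_1)}
   \int K^{-1}(\cdot,w_1)\,K^{-1}(b_1,\cdot)
\end{equation}
at the nodes. This is an affine function of $X$ with bounded
coefficients. It equals $1$ at $v_0$ and $0$ at the other corners, so
(H3) identifies its limit.
\end{proof}

Add an edge $e_*$ of weight one from $w_1$ to $b_1$, drawn outside around
$v_0$. By Lemma~\ref{lem:four}, $e_*$ is single with probability bounded
below, and then its loop is $\eta\cup e_*$.
Sections~\ref{sec:marks}--\ref{sec:arms} apply to the new graph. Indeed,
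$K$ is unchanged on compact sets, and the edge $e_*$ costs only a factor
$n^{2C_1}$ in~\eqref{eq:unsigned}. Thus Theorem~\ref{thm:arms}, tightness
and Lemma~\ref{lem:limit} hold for $\eta$.

Reveal $\eta$ two edges at a time. For a stopping time $\sigma$ put
$M_\sigma(z)=\EE[\chi(z)\mid\eta[0,\sigma]]$. Given the past, the rest of
$\eta$ is the double-dimer path from the tip $w_*$ to $b_1$ in the graph
$\GG'$ obtained by deleting the earlier vertices.

\begin{lemma}[Maximum principle]\label{lem:max}
Every face of $\GG\cup e_*$ with $M_\sigma>t$ is joined to the face $v_0$
by a dual path in $\{M_\sigma>t\}$. Every face with $M_\sigma<t$ is joined
to the outer face by a dual path in $\{M_\sigma<t\}$.
\end{lemma}

\begin{proof}
The increments of $M_\sigma$ form a divergence-free flow. The boundary of
a component of $\{M_\sigma>t\}$ or $\{M_\sigma<t\}$ contains a directed
cycle of this flow. A directed cycle that uses the explored path also
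uses $e_*$, which borders the two distinguished faces. It thus suffices
to exclude directed cycles in $\GG'$.

The bounded faces of $\GG'$ are faces of $\GG$, and $w_*,b_1$ lie on its
outer face. As in~\eqref{eq:passage}, the flow on $\GG'$ is a constant
times $K(e)F(b_e)G(w_e)$, where $F$ and $G$ are the column $w_*$ and the
row $b_1$ of its inverse Kasteleyn matrix. Along a directed cycle of
length $2m$, the product of these numbers has sign $(-1)^m$. By
Kasteleyn's rule it has sign $(-1)^{m+1+l}$, where $l$ is the number of
enclosed vertices. So $l$ is odd.

A directed cycle survives small changes of the weights, so we may take
them generic. Choose an innermost directed cycle. No edge with nonzero
flow leaves it toward the inside, since following the flow would produce
a smaller one. Fix a perfect matching $\mu$ of $\GG'$. For generic
weights, $F(b)\ne0$ exactly when an alternating path, with first and last
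edge in $\mu$, joins $w_*$ to $b$. If $w$ is on the cycle, it has a
neighbor $b$ with $F(b)\ne0$. Truncating or extending the alternating
path to $b$ shows that $F(\mu(w))\ne0$. Since $G(w)\ne0$, the edge
$w\mu(w)$ carries flow. The same holds at black vertices of the cycle.
Hence $\mu$ matches the enclosed vertices among themselves, and $l$ is
even, a contradiction.
\end{proof}

\subsection{Boundary values}

Put $\DD_\varepsilon=\{|z|<1-\varepsilon\}$. Run an independent Brownian
motion $Y$ from $z$ until the time $T'$ when it hits
$\eta[0,\sigma]\cup\partial\DD_\varepsilon$. Let $\mathcal V$ be $1$ or
$0$ if it hits the left or right side of the path, and $\hm(Y_{T'})$
otherwise. Let $h_\sigma^\varepsilon(z)$ be the average of $\mathcal V$
over $Y$.

\begin{lemma}[The observable]\label{lem:observable}
Uniformly in $\sigma$, the function $M_\sigma$ is within $o(1)$, in
probability, of a harmonic function on compact sets at a fixed distance
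from $\eta[0,\sigma]$. For $z\in\DD$ and $r>0$,
\[
 \lim_{\varepsilon\downarrow0}\limsup_{n\to\infty}\sup_\sigma
 \EE\bigl[|M_\sigma(z)-h^\varepsilon_\sigma(z)|;\,
    \dist(z,\eta[0,\sigma])\ge r\bigr]=0 .
\]
\end{lemma}

\begin{proof}
\emph{Harmonicity.}
Apply Proposition~\ref{prop:local} with $\nu=1$ and the mark $e_*$. If
$\eta[0,\sigma]$ avoids a neighborhood of the disk $U$, it is determined
by the external edges. The sum of $Q_\st$ over the states with a given
past is a fixed multiple of the probability of that past times the
increment of $M_\sigma$. This proves the first claim on small disks, and
a finite cover gives it on compact sets.

Let $T\le T'$ be the first time when $Y$ reaches $\partial\DD_\varepsilon$
or comes within $\rho$ of the past. Optional stopping gives
$M_\sigma(z)=\EE[\chi(Y_T)\mid\eta[0,\sigma]]+o(1)$. It remains to prove
that, on the stated event,
\begin{equation}\label{eq:predict}
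 \EE|\chi(Y_T)-\mathcal V|\longrightarrow0
 \qquad\text{as $n\to\infty$, then $\rho\downarrow0$, then $\varepsilon\downarrow0$.}
\end{equation}

\emph{The two ways to exit.}
At the hitting point of $\partial\DD_\varepsilon$, which is independent of
$\eta$, Lemma~\ref{lem:four} gives
$\EE|\chi-\hm|=2\EE[\hm(1-\hm)]+o(1)$. This tends to zero with
$\varepsilon$. If $Y$ hits the path instead, then
$\chi(Y_{T'-})=\mathcal V$. So it suffices to show that the future of
$\eta$ is unlikely to meet $Y[T,T']$.

By Beurling's estimate, $Y[T,T']$ has diameter at most $\sqrt\rho$ with
high probability. The motion comes within $r'$ of the tip with
probability $O(1/\log(1/r'))$. Away from the tip, an encounter with the
future gives four arms from a box of side $C\sqrt\rho$ to distance
$\min(r',\varepsilon)/2$. By Theorem~\ref{thm:arms}, the expected number
of such boxes in a grid is bounded independently of $\rho$ as
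$n\to\infty$. The motion hits each of them with probability
$O(1/\log(1/\rho))$. Letting $\rho\downarrow0$ and then $r'\downarrow0$
proves~\eqref{eq:predict}.
\end{proof}

Choose $\varepsilon_n\downarrow0$ so slowly that the conclusion holds
with $\varepsilon=\varepsilon_n$, and that the tiles meeting
$\DD_{\varepsilon_n}$ have diameters tending to zero. Write
$h_\sigma=h_\sigma^{\varepsilon_n}$.

Fix $\varepsilon_0>0$, and let $\tau$ be the first exploration time at
which $\eta$ has entered $\DD_{\varepsilon_0}$. If this never happens,
$\chi$ is constant on $\DD_{\varepsilon_0}$. By Lemma~\ref{lem:four}, the
probability of that tends to zero as $n\to\infty$ and then
$\varepsilon_0\downarrow0$. We work on the complementary event. Let $D_n$
be the component of $0$ in $\DD_{\varepsilon_n}\setminus\eta[0,\tau]$. It
is simply connected. Along a subsequence, couple so that $D_n\to D$ in
the Carath\'eodory sense and $M_\tau,h_\tau\to M$ locally uniformly. Then
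$\DD_{\varepsilon_0}\subset D\subset\DD$ and $M$ is harmonic.

\begin{lemma}[One boundary arc]\label{lem:arc}
Almost surely $M$ is the harmonic measure of a nontrivial proper arc of
prime ends of $D$. In the uniformizing coordinate, the tip $\eta(\tau)$
converges to the endpoint that has this arc on its left.
\end{lemma}

\begin{proof}
\emph{Values $0$ and $1$.}
Given the past and $Y$, the variable $\chi(Y_T)$ is Bernoulli with mean
$M_\tau(Y_T)$, while $\mathcal V$ is determined. So~\eqref{eq:predict}
makes $\EE[M_\tau(1-M_\tau)(Y_T)]$ small. The function $M(1-M)$ is
superharmonic, and hence has boundary values zero. Thus $M$ is the
harmonic measure of a measurable set $E$ of prime ends.

\emph{One arc.}
If $E$ is not an arc up to a null set, there are four boundary points in
cyclic order at which $M$ has nontangential limits $1,0,1,0$. For some
$c>0$, we have $M\ge c$ on the geodesic joining the first and third, and
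$M\le1-c$ on the geodesic joining the other two. Truncate the first where
$M>1-c/2$ and the second where $M<c/2$, and approximate them by dual
paths. By Lemma~\ref{lem:max}, the first closes up through $v_0$ within
$\{M_\tau>1-c/2\}$. The second closes up through the outer face within
$\{M_\tau<c/2\}$. Neither extension meets the other closed curve. We get
two closed curves on the sphere with odd intersection number, which is
impossible.

\emph{The tip.}
Let $\beta$ be the final piece of $\eta[0,\tau]$ inside the disk of
radius $\varepsilon_0/2$ about the tip. An earlier visit within $r$ of
the tip would give four arms near $\partial\DD_{\varepsilon_0}$, one of
them from the future. By Theorem~\ref{thm:arms}, this has probability
$O(r)+o(1)$ for fixed $\varepsilon_0$. Suppose there is no such visit.

The segment from the tip toward $0$ is free of the path, up to an error
$O(\delta)$. It divides the slit disk into two parts, each bordering one
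side of $\beta$. With probability at least $c(r)$, Brownian motion from
$0$ arrives in a prescribed part at distance $r/2$ from the tip, and then
circles the tip within distance $r$ without touching the segment. It
then hits the corresponding side of $\beta$. So both sides of $\beta$
have harmonic measure at least $c(r)$. They are boundary arcs adjacent to
the tip, on which $h_\tau$ equals $1$ and $0$. The claim follows on
letting $r\downarrow0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sle}}

\emph{The driving function.}
Take the boundary arc of $D_n$ to the left of the tip that has harmonic
measure $h_\tau(0)$ from $0$. Let $\Theta_n$ map $D_n$ onto the upper
half-plane and this arc onto the negative axis, with the tip sent to $0$
and $|\Theta_n(0)|=1$. By Lemma~\ref{lem:arc}, $\Theta_n$ converges to a
conformal map $\Theta$ of $D$. The boundary values of $h_\tau$ lie in
$[0,1]$ and converge weakly to an indicator, so they converge in $L^1$.

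Follow $\Theta_n(\eta)$ after $\tau$, until $\eta$ next meets
$\partial\DD_{\varepsilon_n}$. This is a simple curve, with Loewner maps
$g_t$ and driving function $\mathsf W_t$. At a stopping time $\sigma$
with bounded capacity $t$ and bounded driving function,
Lemma~\ref{lem:observable} gives
\[
 M_\sigma(z)=\pi^{-1}\arg\bigl(g_t(\Theta_n(z))-\mathsf W_t\bigr)+o(1)
\]
in probability, locally uniformly away from the curve. The left side is a
martingale. If $t\le\lambda^2$ and $\sup|\mathsf W|\le\lambda$, then for
fixed $u$ in the half-plane,
\[
 \arg(g_t(u)-\mathsf W_t)=\arg u-\mathsf W_t\,\Im u^{-1}
   -\tfrac12(\mathsf W_t^2-4t)\,\Im u^{-2}+O(\lambda^3).
\]
Stop each time that $\mathsf W$ has moved by $\lambda$ or $t$ has grown
by $\lambda^2$, and use two values of $u$. The conditional means of
$\Delta\mathsf W$ and $(\Delta\mathsf W)^2-4\Delta t$ are then
$O(\lambda^3)+o(1)$. By the Skorokhod embedding argument
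of~\cite[Section~3.3]{LSW} and~\cite{SS}, $\mathsf W$ converges, up to
the exit time, to a Brownian motion of variance $4t$ independent of the
past.

The $\SLE_4$ trace is simple, transient, and meets the real line only at
$0$~\cite{RS}. By continuity of the Loewner flow, the discrete curve up
to bounded capacity stays near this trace and comes close to each of its
points, in order. An exit at bounded capacity would therefore occur near
$0$. But a neighborhood of $0$ in the real line is the image of the two
sides of $\beta$, which $\eta$ cannot touch. So the capacity at the exit
time tends to infinity.

\emph{The curve.}
Let $\eta_\infty$ be the limit of $\eta$, and let $\mathcal L\subset D$ be
the preimage under $\Theta$ of the open $\SLE_4$ trace. Then
$\eta_\infty$ covers $\mathcal L$. For a probe $z\in D\setminus\mathcal L$,
the limiting martingale tends, as $t\to\infty$, to the indicator of the
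left side of $\mathcal L$. Since
$\EE|\chi(z)-M_\sigma(z)|=2\EE[M_\sigma(1-M_\sigma)(z)]$, the indicator of
$\eta_\infty$ agrees with it. By Lemma~\ref{lem:limit}(ii),
$\eta_\infty$ has no point in $D\setminus\mathcal L$. By
Lemma~\ref{lem:limit}(i), it runs through $\mathcal L$ once and
monotonically. At all other times it is outside
$D\supset\DD_{\varepsilon_0}$. Its distance from $\mathcal L$ as a curve
is therefore at most $2\varepsilon_0$.

\emph{Removing $\varepsilon_0$.}
As $\varepsilon_0\downarrow0$, the normalized conformal maps from $\DD$
onto $D$ converge to the identity, uniformly in the metric $d$, by the
Schwarz lemma. By Lemma~\ref{lem:four}, any limit of $M$ is a random
harmonic function with values in $[0,1]$ and mean $\hm$. Its boundary
values must be those of $\hm$, so it equals $\hm$. The two endpoints in
Lemma~\ref{lem:arc} therefore converge to $x$ and $y$. Every
subsequential limit of $\eta$ is thus chordal $\SLE_4$ from $x$ to $y$.
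\qed

\end{document}
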